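\documentclass[11pt]{article}
\usepackage{amssymb,amsfonts,amsthm,amsmath}
\usepackage[margin=1in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Supp}{\operatorname{Supp}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\title{Free subgroups of topological full groups\\ and almost laws for bounded permutations of the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a subshift whose topological full group contains a non-abelian free group has complexity at least $\exp(c\sqrt n)$. In particular, full groups of subshifts of polynomial complexity, minimal or not, have no such subgroups. Matte Bon asked how slow the complexity can be, and his nearly quadratic lower bound was the best one available. The proof rests on a universal statement about permutations of $\Z$. For every $K$ there is a random non-trivial word of length at most $n$ which, evaluated on any two permutations of displacement at most $K$, moves a given point with probability at most $\exp(-c\sqrt n)$. As another consequence, any two permutations of $\{1,\dots,M\}$ of bounded displacement satisfy a relation of length $O(\log^2M)$.
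\end{abstract}

\section{Introduction}

In 1990 van Douwen \cite{vD} constructed a faithful action of a non-abelian free group on $\Z$ in which each generator moves points by a bounded amount. In dynamical terms, his construction embeds a free group in the topological full group of a subshift; see \cite[Proposition 3.7.1]{Cor}. Full groups of full shifts are now known to contain all finitely generated right-angled Artin groups \cite{Salo}. Elek and Monod \cite{EM} found free subgroups even for a minimal action of $\Z^2$.

For a single homeomorphism, minimality rules this out: Juschenko and Monod \cite{JM} proved that the full group of a minimal Cantor system is amenable. Matte Bon \cite{MB} found an obstruction of a different kind, which does not need minimality. If a subshift has no isolated periodic points and its complexity is $o(n^2/\log^2n)$, then its full group has the Liouville property, so it is amenable and has no non-abelian free subgroup. Van Douwen's subshifts have exponential complexity. Matte Bon asked where, between these two rates, free subgroups first appear \cite[Question 1.6]{MB}. To our knowledge neither bound has been improved since.

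The exponent $2$ in \cite{MB} comes from the diffusive scaling of the random walk, and one might expect free subgroups to appear just above it. We show that they do not appear at any polynomial rate.

\begin{thm}\label{T:subshift}
Let $(\Sigma,\tau)$ be a subshift with complexity $\rho$. If the topological full group $[[\tau]]$ contains a non-abelian free group, then there is $c>0$ such that
\[\rho(n)\geq \exp(c\sqrt n)\qquad\text{for every } n\geq1.\]
\end{thm}

Nothing is assumed about minimality, periodic points or invariant measures. The theorem does not determine the exact threshold: a gap remains between $\exp(c\sqrt n)$ and exponential complexity (Question \ref{Q}). It also makes no claim about amenability, which plays no part in the proof.

Theorem \ref{T:subshift} follows from the quantitative Theorem \ref{T:relation} below.

\subsection{Full groups, complexity and short relations}

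Let $X$ be a compact, metrizable, totally disconnected space and $\tau$ a homeomorphism of $X$. The \emph{topological full group} $[[\tau]]$ consists of the homeomorphisms $g$ of $X$ that can be written as $g(x)=\tau^{k_g(x)}x$ with $k_g\colon X\to\Z$ continuous. We call $k_g$ an \emph{orbit cocycle} of $g$. It need not be unique when $\tau$ has periodic points, and any choice will do.

For a finite clopen partition $\cP$ of $X$, let $\rho_\cP(n)$ be the number of non-empty atoms of $\cP\vee\tau^{-1}\cP\vee\dots\vee\tau^{-(n-1)}\cP$. A \emph{subshift} is a closed shift-invariant subset $\Sigma$ of $\mathcal A^\Z$, where $\mathcal A$ is a finite alphabet, together with the shift $\tau$. Its \emph{complexity} $\rho(n)$ is the number of words of length $n$ that occur in its elements.

Throughout, $F$ is the free group with basis $a,b$, and $|w|$ is the length of $w\in F$. A \emph{relation of length at most $n$} between two elements $g,h$ of a group is an element $w\in F\setminus\{1\}$ with $|w|\le n$ and $w(g,h)=1$.

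\begin{thm}\label{T:relation}
For every $K\ge1$ there are $c>0$ and $n_0\geq 1$ with the following property. Let $(X,\tau)$ and $\cP$ be as above. Let $g,h\in[[\tau]]$ have orbit cocycles that are constant on the pieces of $\cP$ and bounded by $K$ in absolute value. If $n\geq n_0$ and
\[\rho_\cP(2Kn+1)<\exp(c\sqrt n),\]
then $g$ and $h$ satisfy a relation of length at most $n$.
\end{thm}

The constants depend on $K$ only, and not on the system. They come from a compactness argument, so we do not have explicit values.

\subsection{Almost laws and applications}

An action of $F$ on $\Z$ is \emph{$K$-bounded} if $a$ and $b$ move every integer by at most $K$. By van Douwen's example, no non-trivial word acts trivially in all $K$-bounded actions once $K\geq2$. Our main technical result is that a suitable \emph{random} word nearly does.

\begin{thm}\label{T:almost}
For every $K\ge1$ there are $c>0$ and $n_0\ge1$ with the following property. For every $n\geq n_0$ there is a probability measure $\nu_n$ on $\{w\in F: w\neq1,\ |w|\le n\}$ such that, for every $K$-bounded action of $F$ on $\Z$ and every $j\in\Z$,
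\[\nu_n\{w: w \text{ moves } j\}\leq \exp(-c\sqrt n).\]
\end{thm}

The measure $\nu_n$ is chosen before the action. It can therefore be tested against many actions at once, which gives Theorem \ref{T:relation} and the following consequences.

\begin{cor}\label{C:applications}
Fix $K\geq1$, and let $c,n_0$ be as in Theorem \ref{T:almost}.
\begin{enumerate}
\item There is $C=C(K)$ such that, for every $M\ge2$, any two permutations of $\{1,\dots,M\}$ that move each point by at most $K$ satisfy a relation of length at most $C\log^2M$.
\item Let $F$ act faithfully on a set. Suppose that each orbit admits an injection into $\Z$ under which $a$ and $b$ move points by at most $K$. Then for $n\geq n_0$ the Schreier graphs of the action contain at least $\exp(c\sqrt n)$ pairwise non-isomorphic rooted labelled balls of radius $n$.
\item Let $(X,\tau)$ be any system as above, possibly of positive entropy, and let $g,h\in[[\tau]]$ have orbit cocycles bounded by $K$. For every Borel probability measure $m$ on $X$ and every $n\geq n_0$ there is $w\neq1$ with $|w|\leq n$ and
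\[m\{x: w(g,h)x\neq x\}\leq\exp(-c\sqrt n).\]
\end{enumerate}
\end{cor}

The displacement bound in the first statement cannot be dropped. With probability tending to $1$, two uniform random permutations of $M$ points have no relation shorter than a constant times $M^{1/3}$ \cite{Eb}.

\begin{question}\label{Q}
Can the full group of a subshift of zero entropy contain a non-abelian free group? If so, is the exponent $1/2$ in Theorem \ref{T:subshift} optimal?
\end{question}

Several of the tools we use are due to others. Thom \cite{Thom} used iterated commutators to produce words that are close to the identity on all of a compact Lie group. Kozma and Thom \cite{KT} combined random words with commutators to obtain short laws for symmetric groups. The fact that commutators shrink small supports goes back to Bochert. Dahmani, Fujiwara and Guirardel \cite{DFG} used it to find relations between interval exchanges; see also \cite{Gou}. Nekrashevych \cite{Nek} combined compactness with commutators to exclude free subgroups of groups acting on rooted trees. The action on the images of a half-line is the starting point of \cite{JM}, and counting by means of a Gaussian estimate is the method of \cite{MB}. The new point here is that the space of \emph{all} $K$-bounded actions carries one almost law to start the commutator iteration (Proposition \ref{P:seed}).

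\subsection{Idea of the proof and organization}

In any bounded action, some non-trivial element of $F$ preserves a half-line. The reason is that a random word of length $n$ disturbs a half-line only in a window of size about $\sqrt n$, and that leaves too few possible images for $F$ to act on them freely. If an element preserves a half-line, then by Poincar\'e recurrence its orbits are almost surely finite, for any invariant probability measure on the space of actions. A high power of it therefore has small support. Taking commutators, we obtain a non-trivial word of small support for each invariant measure. An entropy argument removes the invariance assumption, and the Hahn--Banach theorem then gives a single random word that works at every point of every action. Finally, the commutator of two independent copies of this word is about four times longer and has its failure probability squared. Iterating gives the rate $\exp(-c\sqrt n)$.

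Section \ref{S:prelim} introduces the space of bounded actions and collects elementary facts. Section \ref{S:proof} contains the proofs of the results above, and Section \ref{S:examples} gives examples. The Appendix proves the lemma on invariant measures.

\section{Preliminaries}\label{S:prelim}

Fix $K\ge1$. Put $S=\{a^{\pm1},b^{\pm1}\}$ and $\N=\{0,1,2,\dots\}$. All actions are on the left, and $[u,v]=uvu^{-1}v^{-1}$.

Let $\Omega$ be the set of $K$-bounded actions of $F$ on $\Z$. We write $w^\omega$ for the permutation by which $w\in F$ acts in $\omega\in\Omega$. A pointwise limit of permutations of displacement at most $K$ is again such a permutation. Hence $\Omega$ is compact and metrizable for the topology of pointwise convergence of the pair $(a^\omega,b^\omega)$.

\begin{lemma}\label{L:local}
Suppose that $a^\omega=a^{\omega'}$ and $b^\omega=b^{\omega'}$ on $[-Kn,Kn]$. Then $w^\omega(0)=w^{\omega'}(0)$ whenever $|w|\leq n$.
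\end{lemma}

\begin{proof}
Apply the letters of $w$ one at a time. After $i<n$ letters the point lies in $[-Ki,Ki]$. Its images and preimages under $a^\omega$ and $b^\omega$ lie in $[-Kn,Kn]$, so they are the same for $\omega'$.
\end{proof}

Conjugation by the unit translation defines a homeomorphism $\sigma$ of $\Omega$, which satisfies
\begin{equation}\label{E:shift}
w^{\sigma^j\omega}(i)=w^\omega(i+j)-j\qquad(w\in F,\ i,j\in\Z).
\end{equation}
The group $F$ acts on $\Omega$ by moving the origin:
\[w\cdot\omega=\sigma^{w^\omega(0)}\omega.\]
This is an action by \eqref{E:shift}, and it is continuous by Lemma \ref{L:local}. Every $\sigma$-invariant subset of $\Omega$ is $F$-invariant. For $w\in F$ consider the clopen set
\[\Supp w=\{\omega\in\Omega: w^\omega(0)\neq0\}.\]
It follows directly from \eqref{E:shift} that
\begin{equation}\label{E:supp}
\Supp (w^{-1})=\Supp w,\qquad \Supp(uv)\subset\Supp u\cup\Supp v,\qquad \Supp(vuv^{-1})=v\cdot\Supp u.
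\end{equation}

The next lemma is classical.

\begin{lemma}\label{L:bochert}
Let $u,v$ be permutations of a set, and let $I$ be the set of points moved by both. Then every point moved by $[u,v]$ lies in $I\cup u(I)\cup v(I)$.
\end{lemma}

\begin{proof}
Let $x\notin I\cup u(I)\cup v(I)$. If $u$ and $v$ both fix $x$, so does $[u,v]$. Suppose that $u$ moves $x$, so that $v$ fixes $x$. The point $u^{-1}x$ is moved by $u$ and is not in $I$, so it is fixed by $v$. Hence $[u,v]x=uvu^{-1}x=x$. If instead $v$ moves $x$, then in the same way $u$ fixes both $x$ and $v^{-1}x$, and again $[u,v]x=x$.
\end{proof}

We need commutators that are non-trivial in $F$.

\begin{lemma}\label{L:star}
If $u,v\in F\setminus\{1\}$, then $[u,svs^{-1}]\neq1$ for some $s\in\{1,a,b\}$.
\end{lemma}

\begin{proof}
The centralizer $Z$ of $u$ is a maximal cyclic subgroup of $F$, hence malnormal. If it contained $v$, $ava^{-1}$ and $bvb^{-1}$, it would contain $a$ and $b$, which is absurd.
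\end{proof}

\begin{defin}
For $u,v\in F\setminus\{1\}$ we set $u*v=[u,svs^{-1}]$, where $s$ is the first element of the list $1,a,b$ for which this commutator is non-trivial.
\end{defin}

Let $(g_n)$ be the simple random walk on $F$, that is, $g_n=s_n\cdots s_1$ with the $s_i$ independent and uniform in $S$. We use two standard estimates. By Kesten's computation of the spectral radius \cite{Kes},
\begin{equation}\label{E:kesten}
\P(g_n=g)\leq(\sqrt3/2)^n\qquad\text{for all } g\in F.
\end{equation}
The Varopoulos--Carne inequality \cite{Var,Car} states that a symmetric Markov kernel $p$ on a countable set satisfies $p_n(y,z)\le2\exp(-d(y,z)^2/2n)$, where $d$ is the distance in the graph of possible transitions. For $\omega\in\Omega$ the process $g_n^\omega(y)$ is a symmetric Markov chain with steps of size at most $K$. It has at most $2Kn+1$ possible positions at time $n$, so
\begin{equation}\label{E:carne}
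\P\big(|g_n^\omega(y)-y|\geq t\big)\leq 2(2Kn+1)\exp\Big(-\frac{t^2}{2K^2n}\Big)\qquad(y\in\Z,\ t>0).
\end{equation}

\section{Proofs of the main results}\label{S:proof}

\subsection{Words that preserve a half-line}

For $g\in F$ let
\[E_g=\{\omega\in\Omega:\ g^\omega(j+\N)=j+\N\text{ for some } j\in\Z\}.\]
Whether $g^\omega$ preserves $j+\N$ depends only on its values on $[j-K|g|,j+K|g|]$, so $E_g$ is open. It is $\sigma$-invariant, and therefore $F$-invariant.

\begin{lemma}\label{L:cut}
For every $\omega\in\Omega$ there is $g\in F\setminus\{1\}$ with $g^\omega(\N)=\N$. Consequently, $\Omega=E_{h_1}\cup\dots\cup E_{h_r}$ for some $h_1,\dots,h_r\in F\setminus\{1\}$.
\end{lemma}

\begin{proof}
Suppose that the stabilizer of $\N$ in the action $\omega$ is trivial, so that the map $g\mapsto g^\omega(\N)$ is injective. Let $R=\lceil n^{2/3}\rceil$, and let $A_n$ be the set of $g\in F$ for which the symmetric difference $g^\omega(\N)\triangle\N$ is contained in $[-R,R]$. By injectivity, $|A_n|\leq2^{2R+1}$. By \eqref{E:kesten},
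\[\P(g_n\in A_n)\leq 2^{2R+1}(\sqrt3/2)^n\longrightarrow0.\]

On the other hand, \eqref{E:carne} shows that with probability tending to $1$,
\begin{equation}\label{E:small}
|g_n^\omega(y)-y|<R\qquad\text{for all } y\in[-Kn,Kn].
\end{equation}
Assume \eqref{E:small}, and let $z=g_n^\omega(y)$ belong to $g_n^\omega(\N)\triangle\N$. Exactly one of $y,z$ lies in $\N$, and $|y-z|\leq Kn$, so $y\in[-Kn,Kn]$. Then $|y-z|<R$, which forces $z\in[-R,R]$. Thus $\P(g_n\in A_n)\to1$, a contradiction.

The second assertion follows from the first by compactness.
\end{proof}

\begin{lemma}\label{L:power}
Let $m$ be an $F$-invariant probability measure on $\Omega$, and let $g\in F$. Then
\[m\big(E_g\cap\Supp (g^{N!})\big)\longrightarrow0\qquad\text{as } N\to\infty.\]
\end{lemma}

\begin{proof}
Let $O(\omega)\subset\Z$ be the orbit of $0$ under $g^\omega$. By \eqref{E:shift},
\begin{equation}\label{E:orbit}
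O(g^i\cdot\omega)=O(\omega)-(g^i)^\omega(0)\qquad(i\in\Z).
\end{equation}
Let $W$ be the Borel set of those $\omega$ for which $O(\omega)$ is infinite and has minimum $0$. If $\omega$ and $g^i\cdot\omega$ both lie in $W$, then \eqref{E:orbit} gives $(g^i)^\omega(0)=0$, and so $i=0$ because the orbit is infinite. The sets $g^i\cdot W$ are therefore pairwise disjoint. They all have the same measure, so $m(W)=0$.

By \eqref{E:orbit} again, every $\omega$ for which $O(\omega)$ is infinite and bounded below lies in some $g^i\cdot W$. Such $\omega$ thus form a null set. The same holds for orbits that are infinite and bounded above.

If $\omega\in E_g$, then $O(\omega)$ is contained in a half-line or in its complement, so it is bounded on one side. Hence $O(\omega)$ is finite for $m$-almost every $\omega\in E_g$. Finally, $|O(\omega)|\leq N$ implies $\omega\notin\Supp(g^{N!})$.
\end{proof}

\begin{prop}\label{P:invariant}
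For every $F$-invariant probability measure $m$ on $\Omega$ and every $\delta>0$ there is $w\in F\setminus\{1\}$ with $m(\Supp w)<\delta$.
\end{prop}

\begin{proof}
Let $E\subset\Omega$ be an $F$-invariant Borel set. By \eqref{E:supp}, the quantity $\|w\|_E=m(E\cap\Supp w)$ is subadditive in $w$ and invariant under inversion and conjugation. The commutator $u*v$ is a product of conjugates of $u$ and $u^{-1}$, one of each. It is also such a product for $v$. Therefore
\begin{equation}\label{E:min}
\|u*v\|_E\leq2\min(\|u\|_E,\|v\|_E).
\end{equation}

Take $h_1,\dots,h_r$ from Lemma \ref{L:cut} and write $E_i=E_{h_i}$. By Lemma \ref{L:power} there is $N$ such that the elements $u_i=h_i^{N!}$ satisfy $\|u_i\|_{E_i}<\delta/(r2^r)$ for all $i$. They are non-trivial, since $F$ is torsion-free. Put $w_1=u_1$ and $w_i=w_{i-1}*u_i$ for $2\le i\le r$. Then $w_r\neq1$, and \eqref{E:min} gives $\|w_r\|_{E_i}\leq2^r\|u_i\|_{E_i}<\delta/r$ for each $i$. The sets $E_i$ cover $\Omega$, so $m(\Supp w_r)<\delta$.
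\end{proof}

\subsection{One random word for all actions}

The group $F$ is not amenable, but its orbits in $\Omega$ are small enough for the following fixed point property to hold. The proof is in the Appendix.

\begin{lemma}\label{L:fixed}
Every non-empty, convex, weak-$*$ closed, $F$-invariant set of probability measures on $\Omega$ contains an $F$-invariant measure.
\end{lemma}

\begin{defin}
A probability measure $\nu$ on $F$ is \emph{$(n,\delta)$-good} if it is supported on non-trivial elements of length at most $n$ and
\[\nu\{w: w^\omega(j)\neq j\}\leq\delta\qquad\text{for all }\omega\in\Omega,\ j\in\Z.\]
\end{defin}

By \eqref{E:shift} it is enough to check the inequality for $j=0$.

\begin{prop}\label{P:seed}
For every $\delta>0$ there are $n\geq1$ and an $(n,\delta)$-good measure.
\end{prop}

\begin{proof}
In the Banach space $C(\Omega)$, let $\mathcal K$ be the convex hull of the indicator functions of the sets $\Supp w$, $w\neq1$. Let $\mathcal U$ be the open convex set $\{f:\max f<\delta\}$. The coefficients of an element of $\mathcal K\cap\mathcal U$ define a good measure, so we must show that this intersection is non-empty.

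Suppose that it is empty. By the Hahn--Banach theorem there is a non-zero signed measure $m$ on $\Omega$ such that $m(f)<m(f')$ for all $f\in\mathcal U$ and $f'\in\mathcal K$. The functional $m$ is bounded above on $\mathcal U$, and $\mathcal U$ is stable under subtracting non-negative functions, so $m$ is positive. Normalize it to have mass $1$. All constants less than $\delta$ belong to $\mathcal U$, whence
\begin{equation}\label{E:bad}
m(\Supp w)\geq\delta\qquad\text{for every } w\in F\setminus\{1\}.
\end{equation}

The probability measures that satisfy \eqref{E:bad} therefore form a non-empty convex set. This set is closed because each $\Supp w$ is clopen, and it is $F$-invariant by the last identity in \eqref{E:supp}. By Lemma \ref{L:fixed} it contains an invariant measure, which contradicts Proposition \ref{P:invariant}.
\end{proof}

\subsection{Amplification}

\begin{lemma}\label{L:square}
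Let $u,v$ be independent random elements of $F$ with the same $(n,\delta)$-good law. Then the law of $u*v$ is $(4n+4,\,9\delta^2)$-good.
\end{lemma}

\begin{proof}
By definition $u*v$ is non-trivial, and its length is at most $2n+2(n+2)$.

Fix $\omega\in\Omega$ and $j\in\Z$, and drop the superscript $\omega$. Fix also $s\in\{1,a,b\}$ and put $v'=svs^{-1}$. Then $v'$ is independent of $u$. It moves a given point $y$ exactly when $v$ moves $s^{-1}y$, which has probability at most $\delta$.

Let $I$ be the set of integers moved by both $u$ and $v'$. By independence, $\P(j\in I)\leq\delta^2$. Next, $j\in u(I)$ if and only if $u$ moves $j$ and $v'$ moves $u^{-1}j$. Conditionally on $u$, the point $u^{-1}j$ is deterministic, so $\P(j\in u(I))\leq\delta^2$. Conditioning on $v'$ instead gives $\P(j\in v'(I))\leq\delta^2$. By Lemma \ref{L:bochert}, $[u,v']$ moves $j$ with probability at most $3\delta^2$.

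The element $u*v$ is one of the three commutators $[u,svs^{-1}]$, so a union bound over $s$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:almost}]
Put $\delta_0=1/(9e)$. By Proposition \ref{P:seed} there is an $(\ell_0,\delta_0)$-good measure for some $\ell_0$ that depends only on $K$. Applying Lemma \ref{L:square} repeatedly, we get $(\ell_i,\delta_i)$-good measures, where $\ell_{i+1}=4\ell_i+4$ and $\delta_{i+1}=9\delta_i^2$. With $n_0=\ell_0+2$ we have
\[\ell_i\leq4^in_0,\qquad \delta_i=\tfrac19\exp(-2^i).\]
Given $n\geq n_0$, choose $i$ such that $4^in_0\leq n<4^{i+1}n_0$, and let $\nu_n$ be the $i$-th measure. Then $\ell_i\leq n$ and $2^i>\sqrt n/(2\sqrt{n_0})$. The theorem holds with $c=1/(2\sqrt{n_0})$.
\end{proof}

We will apply the theorem mostly in the following form, which is a union bound.

\begin{cor}\label{C:union}
Let $n\geq n_0$. Given fewer than $\exp(c\sqrt n)$ pairs $(\omega,j)\in\Omega\times\Z$, there is $w\in F\setminus\{1\}$ with $|w|\leq n$ such that $w^\omega(j)=j$ for all of these pairs.
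\end{cor}

\subsection{Back to topological full groups}

\begin{proof}[Proof of Theorem \ref{T:relation}]
For $x\in X$ define two maps $\Z\to\Z$ by
\[j\mapsto j+k_g(\tau^jx),\qquad j\mapsto j+k_h(\tau^jx).\]
They are bijections. If $x$ is not periodic, this is because $g$ and $h$ permute the $\tau$-orbit of $x$. If $x$ has least period $p$, each map commutes with translation by $p$ and induces a bijection of $\Z/p\Z$, so it is again bijective. Taking these maps as the images of $a$ and $b$, we obtain an action $\omega_x\in\Omega$. The map $j\mapsto\tau^jx$ is $F$-equivariant, so
\begin{equation}\label{E:lift}
w(g,h)x=\tau^{w^{\omega_x}(0)}x\qquad(w\in F,\ x\in X).
\end{equation}

Let $c,n_0$ be as in Theorem \ref{T:almost}. The partition $\bigvee_{|j|\leq Kn}\tau^{-j}\cP$ has $\rho_\cP(2Kn+1)<\exp(c\sqrt n)$ non-empty atoms. Choose a point in each. By Corollary \ref{C:union} there is $w\neq1$ with $|w|\leq n$ such that $w^{\omega_x}(0)=0$ for every chosen point $x$. By Lemma \ref{L:local}, the function $x\mapsto w^{\omega_x}(0)$ is constant on each atom, so it vanishes on all of $X$. Now \eqref{E:lift} gives $w(g,h)=1$.
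\end{proof}

\begin{proof}[Proof of Theorem \ref{T:subshift}]
Let $g,h$ freely generate a subgroup of $[[\tau]]$. By compactness there are $K$ and $l$ such that their orbit cocycles are bounded by $K$ and depend only on the coordinates in $[-l,l]$. Let $\cP$ be the partition according to these coordinates. Theorem \ref{T:relation} gives
\[\rho(2Kn+2l+1)=\rho_\cP(2Kn+1)\geq\exp(c\sqrt n)\qquad\text{for all } n\geq n_0.\]
The function $\rho$ is non-decreasing, and $\rho(1)\geq2$ because $\Sigma$ has more than one point. The stated bound follows, with a smaller value of $c$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:applications}]
For (1), extend the two permutations to $\Z$ by the identity. Apply Corollary \ref{C:union} to the points $1,\dots,M$, with $n$ the least integer such that $n\geq n_0$ and $\exp(c\sqrt n)>M$.

For (2), each orbit gives a $K$-bounded action, in which $F$ fixes the integers outside the image of the injection. The rooted labelled ball of radius $n$ about a point determines which words of length at most $n$ fix that point. If there were fewer than $\exp(c\sqrt n)$ types of balls, Corollary \ref{C:union} would give a non-trivial word that fixes every point.

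For (3), Theorem \ref{T:almost} and \eqref{E:lift} show that $\nu_n\{w:w(g,h)x\neq x\}\leq\exp(-c\sqrt n)$ for every $x$. Integrate with respect to $m$ and use Fubini's theorem.
\end{proof}

\begin{remark}
De Cornulier \cite[Question 2a]{Cor} asked for a direct proof, not using amenability, that the full group of a \emph{minimal} subshift has no non-abelian free subgroup. Lemma \ref{L:cut} alone provides one. Given $g,h\in[[\tau]]$ and a point $x$, choose $w\neq1$ that preserves $\N$ in the action $\omega_x$. The set of $y$ such that $w$ preserves $\N$ in $\omega_y$ is open and non-empty. By minimality, every orbit visits it with uniformly bounded gaps. Since $\omega_{\tau y}=\sigma\omega_y$, each permutation $w^{\omega_y}$ preserves every interval of a partition of $\Z$ into intervals of uniformly bounded length. Hence $w(g,h)$ has finite order, and $g,h$ do not generate a free group of rank two.
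\end{remark}

\section{Examples}\label{S:examples}

\subsection{Balanced sequences}

A binary word is \emph{balanced} if, in any two of its subwords of equal length, the numbers of $1$'s differ by at most one. The bi-infinite sequences all of whose finite subwords are balanced form a subshift. It contains every Sturmian subshift and infinitely many periodic orbits, and its complexity is asymptotic to $n^3/\pi^2$ \cite{Mig}. Neither \cite{JM} nor \cite{MB} applies to it. By Theorem \ref{T:subshift}, its full group has no non-abelian free subgroup.

\subsection{Polygonal billiards}

Code each billiard trajectory in a polygon by the sequence of sides that it hits, and take the closure. For a convex polygon whose angles are rational multiples of $\pi$, the resulting subshift has cubic complexity \cite{CHT}. For almost every triangle, the complexity is $O(\exp(n^\varepsilon))$ for every $\varepsilon>0$, by the work of Scheglov \cite{Sch} together with the counting formula in \cite{CHT}. In both cases the full group has no non-abelian free subgroup. The second case uses the stretched exponential form of the theorem, since no polynomial bound is assumed.

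\subsection{A family of Toeplitz subshifts}

For a sequence $e=(e_j)_{j\ge1}$ in $\{0,1,2\}$, define words over the alphabet $\{\star,0,1,2\}$ by $I_1=\star$ and $I_{j+1}=I_je_jI_j$. These words encode the Schreier graphs of the Grigorchuk group with parameter $e$; compare \cite{MB2}. Let $\Sigma$ be the subshift generated by all of them, for all $e$ at once. It has continuum many minimal subsets.

Each $I_j$ has length $2^j-1$, so every word of length at most $2^j$ that occurs in $\Sigma$ is a subword of one of the $3^j$ words $I_{j+1}$. Hence $\rho(n)=O(n^{\log_26})$, and the full group of $\Sigma$ has no non-abelian free subgroup.

\subsection{Positive entropy}

For comparison we recall van Douwen's construction, in a form that makes the entropy arbitrarily small. Fix $L\geq1$. Let $\Sigma_L$ consist of the sequences that carry letters from $\{1,2,3\}$ along an arithmetic progression of difference $L$, with consecutive letters distinct, and a blank symbol elsewhere. Its entropy is $(\log2)/L$.

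For $i\in\{1,2,3\}$ define an involution $t_i\in[[\tau]]$ by setting $t_ix=\tau^Lx$ if $x_0=i$, $t_ix=\tau^{-L}x$ if $x_{-L}=i$, and $t_ix=x$ otherwise. Consider a product $t_{i_r}\cdots t_{i_1}$ with consecutive indices distinct. It sends a non-periodic sequence $x$ with $x_0=i_1,\ x_L=i_2,\ \dots,\ x_{(r-1)L}=i_r$ to $\tau^{rL}x\neq x$. So the $t_i$ generate $\Z/2\Z*\Z/2\Z*\Z/2\Z$, in which $t_1t_2$ and $t_2t_3$ generate a free group.

Thus no positive bound on the entropy excludes free subgroups. Taking $L=1$ also shows that, for $K\geq2$, the probability in Theorem \ref{T:almost} cannot decay faster than exponentially. Indeed, some word has $\nu_n$-mass at least $3^{-n}/2$, and that word moves a point in some $2$-bounded action. Our exponent $1/2$ reflects the fact that a balanced commutator with $r$ entries has length of order $r^2$.

\section*{Appendix: invariant measures from entropy}

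We prove Lemma \ref{L:fixed}. The argument is the usual one by which vanishing entropy makes a stationary measure invariant; see for instance \cite{Kai}. Below, $H$ is Shannon entropy, $D$ is relative entropy, and $\|\cdot\|$ is the total variation norm, that is, the $\ell^1$ norm on discrete spaces.

\begin{proof}[Proof of Lemma \ref{L:fixed}]
Let $\mathcal C$ be a set as in the statement and pick $m\in\mathcal C$. The measures
\[m_n=\sum_{g\in F}\P(g_n=g)\,g_*m,\qquad \overline m_N=\frac1N\sum_{n=0}^{N-1}m_n\]
belong to $\mathcal C$. For $\omega\in\Omega$, let $p_n^\omega$ be the law of $g_n^\omega(0)$. For $s\in S$, let $q_{n,s}^\omega$ be the image of $p_n^\omega$ under $s^\omega$. By \eqref{E:shift},
\[m_n=\int\sum_{j\in\Z}p_n^\omega(j)\,\delta_{\sigma^j\omega}\,dm(\omega),\qquad s_*m_n=\int\sum_{j\in\Z}q_{n,s}^\omega(j)\,\delta_{\sigma^j\omega}\,dm(\omega).\]

The measure $p_{n+1}^\omega$ is the average of the four measures $q_{n,s}^\omega$. Each of these has entropy $H(p_n^\omega)$, because $s^\omega$ is a permutation. Using Pinsker's inequality we get, for every $s\in S$,
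\[H(p_{n+1}^\omega)-H(p_n^\omega)=\frac14\sum_{t\in S}D\big(q_{n,t}^\omega\,\|\,p_{n+1}^\omega\big)\geq\frac18\big\|q_{n,s}^\omega-p_{n+1}^\omega\big\|^2.\]
Sum over $0\le n<N$. Since $p_N^\omega$ is supported in $[-KN,KN]$, its entropy is at most $\log(2KN+1)$. By the Cauchy--Schwarz inequality,
\[\frac1N\sum_{n=0}^{N-1}\big\|q_{n,s}^\omega-p_{n+1}^\omega\big\|\leq\sqrt{\frac{8\log(2KN+1)}{N}}\]
for every $\omega$. Integrating with respect to $m$, we obtain
\[\|s_*\overline m_N-\overline m_N\|\leq\sqrt{\frac{8\log(2KN+1)}{N}}+\frac2N\longrightarrow0.\]
Every weak-$*$ limit point of $(\overline m_N)$ is therefore $F$-invariant, and it lies in $\mathcal C$.
\end{proof}

\end{document}
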